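\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{tikz}
\usepackage{hyperref}

\renewcommand{\Re}{\mathbb R}
\newcommand{\BB}{\mathbf B}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\perim}{perim}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\bd}{bd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The hexagon conjecture for coverings]{A counterexample to Fejes T\'oth's hexagon conjecture for coverings of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

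\begin{abstract}
In 1950, L. Fejes T\'oth proved that if congruent copies of a convex disk $K$ cover the plane and no two of them cross, then their density is at least the area of $K$ divided by the largest area of a hexagon inscribed in $K$. It is a long-standing conjecture that the condition about crossings is superfluous; this was verified by Heppes for fat ellipses, and by G. Fejes T\'oth for convex disks close to a circle. In this paper we disprove the conjecture. We give an explicit convex octagon and a periodic covering by congruent copies of it whose density is smaller than the hexagon bound. We also show that counterexamples exist arbitrarily close to every isosceles triangle with apex angle at most $\frac{\pi}{3}$, and that they can be chosen smooth and strictly convex.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the extremal role of hexagons in planar arrangements. By a \emph{convex disk} we mean a compact, convex subset of the Euclidean plane $\Re^2$ with nonempty interior. A locally finite family of convex disks is a \emph{covering} if its union is $\Re^2$. It is a \emph{convex mosaic} if, in addition, the interiors of its members, called cells, are pairwise disjoint.

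Many proofs that a hexagonal arrangement is optimal follow a method of L. Fejes T\'oth \cite{LFT50, Lagerungen}. One associates a convex mosaic with the arrangement, deduces from Euler's formula that its cells have at most six sides on average, and concludes by the convexity or concavity of a sequence indexed by the number of sides. This is how the Honeycomb Conjecture was proved for convex mosaics. Recently L\'angi and Wang \cite{LW} carried the method over to normed planes, showing that among normal, convex mosaics with unit area cells, a hexagonal one minimizes the average squared perimeter. The convexity needed there comes from a theorem of Dowker \cite{Dowker} on circumscribed polygons. Its counterpart for inscribed polygons is as follows.

\begin{theorem}[Dowker]\label{thm:Dowker}
For a convex disk $K$ and $n \geq 3$, let $a_K(n)$ denote the largest area of a convex polygon with at most $n$ vertices contained in $K$. Then the sequence $\{ a_K(n) \}$ is concave.
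\end{theorem}

The method leaves open what happens if no convex mosaic is available. For the Euclidean honeycomb problem Hales \cite{Hales} showed that hexagons remain optimal. For packings the difficulty does not arise, since nonoverlapping convex disks can be enclosed in nonoverlapping convex polygons. Our subject is the case of coverings, where the question goes back to 1950.

\begin{definition}\label{defn:density}
Let $\BB^2$ be the closed unit disk centered at the origin $o$. The \emph{lower density} of a covering $\F$ is
\[
\liminf_{r \to \infty} \frac{\sum_{C \in \F,\, C \subseteq r\BB^2} \area(C)}{\area(r \BB^2)}.
\]
The \emph{covering density} $\vartheta(K)$ of a convex disk $K$ is the infimum of the lower densities of the coverings by congruent copies of $K$. Two convex disks $K,L$ \emph{cross} if both $K \setminus L$ and $L \setminus K$ are disconnected.
\end{definition}

If no two members of a covering cross, then they can be trimmed to the cells of a convex mosaic. Combined with Theorem~\ref{thm:Dowker}, this leads to the following result \cite{LFT50} (see also \cite{BR}).

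\begin{theorem}[L. Fejes T\'oth]\label{thm:LFT}
Any covering by pairwise noncrossing congruent copies of a convex disk $K$ has lower density at least $\area(K)/a_K(6)$.
\end{theorem}

Crossings appear to be wasteful, and it has been expected ever since that they need not be excluded; for the history of the problem see \cite{BK}, \cite[Chapter 1]{BMP} and \cite{Lagerungen}.

\begin{conjecture}[L. Fejes T\'oth]\label{conj:main}
Every convex disk $K$ satisfies
\begin{equation}\label{eq:conj}
\vartheta(K) \geq \frac{\area(K)}{a_K(6)}.
\end{equation}
\end{conjecture}

A convex disk is called \emph{$r$-fat} if it lies between two concentric circles whose radii have ratio $r \leq 1$. Heppes \cite{Heppes} proved (\ref{eq:conj}) for $0.8561$-fat ellipses, and G. Fejes T\'oth \cite{GFT} for $0.741$-fat ellipses and for all $0.933$-fat convex disks. The work closest to ours is due to A. Bezdek and W. Kuperberg \cite{BK}. By slightly modifying a pentagonal tile, they obtained a convex disk for which every thinnest covering contains crossing pairs. Thus, Conjecture~\ref{conj:main} cannot be proved by eliminating crossings; on the other hand, their example does not decide whether (\ref{eq:conj}) holds.

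Our main result is that Conjecture~\ref{conj:main} is false.

\begin{theorem}\label{thm:main}
Choose a coordinate system whose basis vectors are unit vectors making the angle $\arccos \frac{5}{6}$, and let $K$ be the convex octagon with vertices
\begin{equation}\label{eq:octagon}
\begin{aligned}
v_1&=(0,0), & v_2&=(78,-2), & v_3&=(1878,-2), & v_4&=(1938,0),\\
v_5&=(1880,58), & v_6&=(1,1842), & v_7&=(-1,1836), & v_8&=(-2,45).
\end{aligned}
\end{equation}
Then
\[
\vartheta(K) \leq \frac{716601}{716618} \cdot \frac{\area(K)}{a_K(6)} < \frac{\area(K)}{a_K(6)}.
\]
\end{theorem}

The covering in the proof is the union of four lattice arrangements and uses no reflected copy of $K$. All computations are exact and can be checked by hand. Our second theorem, which is proved without these numerical data, shows that the example is part of a large family.

\begin{theorem}\label{thm:family}
Let $T$ be an isosceles triangle whose equal sides make an angle at most $\frac{\pi}{3}$. Then there are convex octagons violating (\ref{eq:conj}) arbitrarily close to $T$ in the Hausdorff metric.
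\end{theorem}

\begin{corollary}\label{cor:open}
The convex disks violating (\ref{eq:conj}) form a nonempty open set with respect to the Hausdorff metric. For every $r < \frac{1}{2}$, this set contains smooth, strictly convex, $r$-fat disks.
\end{corollary}

In particular, the constant $0.933$ in the result of \cite{GFT} cannot be replaced by any number less than $\frac{1}{2}$. Our examples are not centrally symmetric, and we do not settle Conjecture~\ref{conj:main} for centrally symmetric disks.

As in \cite{BK}, our disks are small perturbations of a tile. We inscribe a pentagon $P$ and a hexagon $Q$ in two copies of $K$, and arrange copies of them periodically so that for each such pair one small pentagonal hole is left. The hole is covered by three tips of disks that stick out of the inscribed polygons, two of which cross. It is larger than any one of these tips, and its area exceeds the total amount by which the areas of $P$ and $Q$ fall short of $a_K(6)$.

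The paper is organized as follows. In Section~\ref{sec:main} we describe the construction and prove Theorem~\ref{thm:main}. In Section~\ref{sec:family} we prove Theorem~\ref{thm:family} and Corollary~\ref{cor:open}. Section~\ref{sec:remarks} contains two questions, and a remark on a problem of Steinhaus studied in \cite{LW}.

Throughout, $\conv(X)$ and $\bd(X)$ stand for the convex hull and the boundary of a set $X$, and $[p,q]$ for the closed segment with endpoints $p,q$. The closed, oriented polygonal curve with consecutive vertices $x_1, \ldots, x_n$ is denoted by $(x_1, \ldots, x_n)$. For such a curve $C$ we write $w_C(z)$ for its winding number about $z$, and $A(C) = \int w_C$ for its signed area.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section and the next one we use a coordinate system whose basis vectors are unit vectors making an angle $\gamma$, and we set $s = 2\cos \gamma$. Then the squared Euclidean length of $(x,y)$ is $x^2+sxy+y^2$. The linear map $R$ given by
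\begin{equation}\label{eq:R}
R(x,y) = (sx+y,\,-x), \qquad R^{-1}(x,y) = (-y,\,x+sy)
\end{equation}
preserves this quadratic form and has determinant $1$, and hence it is a rotation. Both sides of (\ref{eq:conj}) are ratios of areas. Thus, we may normalize area so that the parallelogram spanned by $u$ and $v$ has signed area $\det(u,v)$, computed in our coordinates.

We start with a general way to produce coverings. Let $t,a,b \in \Re^2$ satisfy
\[
\Delta = \det(t,a-b) > 0,
\]
and let $\Lambda$ be the lattice generated by $t$ and $a-b$. Let $\Gamma$ be the group consisting of the translations $z \mapsto z+u$ and the half-turns $z \mapsto a+u-z$, where $u \in \Lambda$. For points $p_1, \ldots, p_5$, we define the curves
\begin{equation}\label{eq:PQH}
\begin{aligned}
P &= (p_1,\ a-p_1,\ a-p_5,\ p_5-t,\ p_4-t),\\
Q &= (p_1,\ p_4-t,\ p_3-t,\ b-p_3,\ b-p_2,\ p_2),\\
H &= (p_1,\ p_2,\ p_3,\ p_4,\ p_5).
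\end{aligned}
\end{equation}

\begin{lemma}\label{lem:covering}
We have
\begin{equation}\label{eq:Delta}
\Delta = 2A(P)+2A(Q)+2A(H).
\end{equation}
Furthermore, assume that $K$ and $K'$ are congruent convex disks and $q$ is a point such that
\begin{itemize}
\item[(i)] $K$ contains the vertices of $Q$ and the points $p_4$, $p_5$, $q$, $q-t$;
\item[(ii)] $K'$ contains the vertices of $P$ and the points $a-p_2$, $a-p_3$, $a-q$.
\end{itemize}
Then the disks $g(K)$ and $g(K')$, where $g \in \Gamma$, cover the plane, and
\[
\vartheta(K) \leq \frac{4 \area(K)}{\Delta}.
\]
\end{lemma}

\begin{proof}
First, we show that the oriented sides of the curves $g(P)$, $g(Q)$, $g(H)$, $g \in \Gamma$, cancel in pairs. We number the sides of each curve in the order given in (\ref{eq:PQH}).
\begin{itemize}
\item The first and the third sides of $P$ are reversed by $z \mapsto a-z$ and $z \mapsto a-t-z$, respectively. The third and the fifth sides of $Q$ are reversed by $z \mapsto b-t-z$ and $z \mapsto b-z$, respectively. These four half-turns belong to $\Gamma$.
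\item The fifth side of $P$ is the reverse of the first side of $Q$.
\item The second and the fourth sides of $P$, and the second, the fourth and the sixth sides of $Q$ are images, under elements of $\Gamma$, of the oriented segments $p_1p_5$, $p_5p_4$, $p_4p_3$, $p_3p_2$ and $p_2p_1$, respectively. These are the five sides of $H$, reversed.
\end{itemize}
Consequently, the locally finite sum
\[
W = \sum_{g \in \Gamma} \left( w_{g(P)} + w_{g(Q)} + w_{g(H)} \right)
\]
does not jump across any side. Thus, it is equal to a constant integer $m$ outside the union of the sides.

The elements of $\Gamma$ preserve orientation, and the translations form a subgroup of index two. Hence, integrating $W$ over a fundamental parallelogram of $\Lambda$ gives $m\Delta = 2A(P)+2A(Q)+2A(H)$. The right-hand side is continuous in $p_1, \ldots, p_5$, so $m$ does not depend on these points. If all of them are $o$, the right-hand side is $\det(a,-t)+\det(-t,b)=\Delta$. Thus $m=1$, which proves (\ref{eq:Delta}).

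Now assume (i) and (ii), and set
\[
H_1=(p_1,p_2,q,p_4,p_5), \qquad H_2=(p_2,p_3,q), \qquad H_3=(p_3,p_4,q).
\]
Then $w_H = w_{H_1}+w_{H_2}+w_{H_3}$ almost everywhere. By our assumptions,
\[
P \subset K', \qquad Q \subset K, \qquad H_1 \subset K, \qquad H_2 \subset a-K', \qquad H_3 \subset K+t.
\]
Since $W=1$, for almost every point $z$ some $\Gamma$-image of one of these five curves has nonzero winding number about $z$. Then $z$ lies in the convex hull of this image, and therefore in $g(K)$ or $g(K')$ for some $g \in \Gamma$. The union of these disks is closed, and thus it is $\Re^2$. Finally, the covering consists of the $\Lambda$-translates of $K$, $K'$, $a-K$ and $a-K'$, so its density is $4\area(K)/\Delta$.
\end{proof}

Figure~\ref{fig:hole} shows the disks around $H$ in our applications of Lemma~\ref{lem:covering}.

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[scale=2.6]
\fill[gray!25] (1.333,0) -- (-0.444,1) -- (0,0) -- cycle;
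\draw[thick] (1.333,0) -- (-0.444,1) -- (0,0) -- cycle;
\draw[thick] (1.333,0) -- (2.5,0);
\draw[thick] (1.333,0) -- (2.4,-0.6);
\draw[thick] (0.333,0) -- (0.8,-0.6);
\draw[thick] (0,0) -- (-1.2,0);
\draw[thick] (-0.444,1) -- (-0.944,1.5);
\draw[thick] (0,0.75) -- (0,1.5);
\draw[dashed] (0,0) -- (0,0.75);
\draw[dashed] (0.333,0) -- (-0.444,1);
\draw[dashed] (0.556,0) -- (-0.444,1);
\foreach \x/\y in {1.333/0, 0/0.75, -0.444/1, 0/0, 0.333/0, 0/0.49}
  \fill (\x,\y) circle (0.016);
\node[above right] at (1.333,0) {$p_1$};
\node[above right] at (0,0.75) {$p_2$};
\node[below left] at (-0.444,1) {$p_3$};
\node[below] at (0,0) {$p_4$};
\node[below] at (0.28,0) {$p_5$};
\node at (0.13,0.52) {$q$};
\node at (1.1,0.9) {$K$};
\node at (-0.35,1.35) {$b-K$};
\node at (-0.8,0.45) {$K+t$};
\node at (-0.4,-0.35) {$K'+t$};
\node at (1.2,-0.35) {$a-K'$};
\node at (2.25,-0.22) {$K'$};
\end{tikzpicture}
\caption{The hole $H$ (shaded) in the limit $N \to \infty$ of Section~\ref{sec:family}, drawn with perpendicular coordinate axes. Solid lines are sides of the inscribed polygons, and dashed lines are sides of the tips of $K$, $a-K'$ and $K+t$. The tip of $a-K'$ is $\conv\{p_1,p_3,p_5\}$; it crosses $K$.}
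\label{fig:hole}
\end{center}
\end{figure}

Next, we estimate the area of a hexagon inscribed in an octagon.

\begin{lemma}\label{lem:hexagon}
Let $K$ be a convex octagon with vertices $v_1, \ldots, v_8$ in counterclockwise order. With indices taken mod $8$, set
\[
e_i = v_{i+1}-v_i, \qquad \delta_i = \det(e_{i-1},e_i), \qquad \delta_i' = \det(e_{i-1},e_{i+1}).
\]
If $\delta_i' \geq 0$ for all $i$, then
\[
2a_K(6) \leq 2\area(K) - \min_{i \neq j} (\delta_i+\delta_j),
\]
with equality if the minimum is attained at two nonconsecutive indices.
\end{lemma}

\begin{proof}
The area of the convex hull of six points is a convex function of each of the points. Hence, $a_K(6)$ is the area of a hexagon obtained by omitting two vertices $v_i, v_j$ of $K$. If they are not consecutive, this removes two nonoverlapping triangles from $K$, of total area $\frac{1}{2}(\delta_i+\delta_j)$. If $j=i+1$, it removes a quadrangle with consecutive side vectors $e_{i-1}, e_i, e_{i+1}$, whose area is $\frac{1}{2}(\delta_i+\delta_{i+1}+\delta_i') \geq \frac{1}{2}(\delta_i+\delta_{i+1})$.
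\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Here $s=\frac{5}{3}$. For the points in (\ref{eq:octagon}), the quantities in Lemma~\ref{lem:hexagon} are the following.
\[
\begin{array}{c|c|r|r}
i & e_i & \delta_i & \delta_i' \\ \hline
1 & (78,-2) & 3506 & 81000\\
2 & (1800,0) & 3600 & 276\\
3 & (60,2) & 3600 & 104400\\
4 & (-58,58) & 3596 & 110798\\
5 & (-1879,1784) & 5510 & 464\\
6 & (-2,-6) & 14842 & 3367073\\
7 & (-1,-1791) & 3576 & 102\\
8 & (2,-45) & 3627 & 139700
\end{array}
\]
All the $\delta_i$ are positive and the directions of the $e_i$ go around once, so $K$ is indeed a convex octagon. We have
\begin{align*}
2\area(K) &= \sum_{i=2}^7 \det(v_i,v_{i+1})\\
&= 3600+3876+112404+3462902+3678+3627 = 3590087.
\end{align*}
The two smallest of the $\delta_i$ are $\delta_1$ and $\delta_7$. Thus, by Lemma~\ref{lem:hexagon},
\begin{equation}\label{eq:hexvalue}
4a_K(6) = 2(3590087-3506-3576) = 7166010.
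\end{equation}

We apply Lemma~\ref{lem:covering} with $K'=\varphi(K)$, where $\varphi(z)=v_2+Rz$, and with
\begin{gather*}
t=(-1907,3), \qquad a=(3284,-1882), \qquad b=(-3,1881), \qquad q=(0,30),\\
p_1=(78,-2), \quad p_2=(-2,45), \quad p_3=(-24,58), \quad p_4=(1,2), \quad p_5=\left( \tfrac{44}{3},0 \right).
\end{gather*}
Then
\begin{equation}\label{eq:detvalue}
\Delta = 1907 \cdot 3763 - 3 \cdot 3287 = 7166180.
\end{equation}

To check (i), observe that $p_1=v_2$, $p_2=v_8$, $b-p_2=v_7$, $p_5 \in [v_1,v_4]$, and
\begin{align*}
p_4-t &= (1908,-1) \in [v_3,v_4], & p_3-t &= (1883,55) \in [v_4,v_5],\\
b-p_3 &= (21,1823) \in \conv\{v_1,v_5,v_6\}, & p_4 &\in \conv\{v_1,v_5,v_6\},\\
q-t &= (1907,27) \in \conv\{v_3,v_4,v_5\}, & q &\in \conv\{v_1,v_6,v_7\}.
\end{align*}
The point $b-p_3$ is close to the side $[v_5,v_6]$, and it is on the correct side of it since $\det(e_5,(20,-19))=21>0$.

To check (ii), we use the formula $\varphi^{-1}(x,y) = \left( -y-2,\ x-78+\frac{5}{3}(y+2) \right)$. It shows that $\varphi^{-1}$ maps $p_1$, $a-p_1$, $a-p_3$, $a-p_5$ and $p_5-t$ to $v_1$, $v_3$, $v_4$, $v_5$ and $v_6$, respectively, and that
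\begin{align*}
\varphi^{-1}(p_4-t) &= \left( -1, 1830+\tfrac{5}{3} \right) \in \conv\{v_1,v_7,v_8\},\\
\varphi^{-1}(a-p_2) &= \left( 1925, -\tfrac{1}{3} \right) \in \conv\{v_3,v_4,v_5\},\\
\varphi^{-1}(a-q) &= \left( 1910, \tfrac{68}{3} \right) \in \conv\{v_3,v_4,v_5\}.
\end{align*}
The first of these points lies on the segment joining $v_7$ to the midpoint of $[v_8,v_1]$. The second one is close to the side $[v_3,v_4]$, and it is on the correct side of it since $\det \left( e_3, \left( 47,\frac{5}{3} \right) \right)=6>0$.

Now Lemma~\ref{lem:covering}, (\ref{eq:hexvalue}) and (\ref{eq:detvalue}) yield
\[
\vartheta(K) \leq \frac{4a_K(6)}{\Delta} \cdot \frac{\area(K)}{a_K(6)} = \frac{7166010}{7166180} \cdot \frac{\area(K)}{a_K(6)}. \qedhere
\]
\end{proof}

\begin{remark}
The identity (\ref{eq:Delta}) gives an independent check of the computation. In the example, $2A(P)=3579259+\frac{2}{3}$, $2A(Q)=3582615$ and $2A(H)=4305+\frac{1}{3}$, and the sum of these numbers is $7166180$.
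\end{remark}

\section{Results about convex disks close to a triangle}\label{sec:family}

In this section we apply the same two lemmas to a family of octagons whose long sides have length of order $N^2$, and whose short sides have length of order $N$.

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Let $\gamma$ be the angle between the equal sides of $T$. Since (\ref{eq:conj}) is invariant under similarities, we may assume that $T=\conv\{ o,(1,0),(0,1) \}$ in the coordinates of Section~\ref{sec:main}. The case $\gamma=\frac{\pi}{3}$ follows from the others by approximation, so we also assume that $\gamma < \frac{\pi}{3}$, that is, $1<s<2$. Set
\[
\beta = \sqrt{s}, \qquad \lambda = \beta^2-\beta, \qquad \kappa = \lambda-1+\frac{1}{\beta} = \frac{(\beta-1)(\beta^2-1)}{\beta}.
\]
As $1 < \beta < \sqrt{2}$, we have
\begin{equation}\label{eq:parameters}
0<\lambda<1, \qquad 0<\kappa<\beta-1,
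\end{equation}
and $(1+\beta)(1-\lambda) = 1+\beta(2-\beta^2) > 1$. Thus, we can fix a number $\eta$ with
\begin{equation}\label{eq:eta}
\frac{1}{1+\beta} < \eta < \min \left\{ 1-\lambda, \frac{1}{\beta} \right\}.
\end{equation}
In what follows $N$ is sufficiently large, and the implicit constants depend only on $\gamma$.

\smallskip
\noindent
\emph{Step 1}, the construction. Let $Y=N^2+(s-1)N+4-2s$, and
\begin{align*}
v_1&=o, & v_2&=(\beta N+4,-1), & v_3&=v_2+(N^2,0),\\
v_4&=v_3+(N,1), & v_5&=v_3+(1,N), & v_6&=(1,Y).
\end{align*}
Set $\varphi(z)=v_2+Rz$ and $a=v_2+\varphi(v_3)$, so that $a-\varphi(z)=v_2-R(z-v_3)$. We define
\begin{equation}\label{eq:points}
\begin{aligned}
p_1 &= a-\varphi(v_3) = v_2,\\
p_3 &= a-\varphi(v_4) = (3-\lambda N,\ N-1),\\
p_5 &= a-\varphi(v_5) = ((\beta-1)N+4-s,\ 0),\\
t &= p_5-\varphi(v_6) = (-N^2-sN-4,\ 2),
\end{aligned}
\end{equation}
and $p_4=(0,1+\lambda)$, $q=(0,\eta N)$. Let $p_2=v_8$ be the point of $[p_1,p_3]$ with first coordinate $-1$. Then
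\[
v_8 = \left( -1,\ N/\beta+\mathcal{O}(1) \right).
\]
Finally, let $v_7$ be the point with first coordinate $-\lambda$ for which $v_7+v_8-p_3$ lies on the line through $v_5$ and $v_6$, and set $b=v_7+v_8$. This line has slope $-1+\mathcal{O}(1/N)$, and the first coordinate of $b-p_3$ is $\lambda N-4-\lambda$. Hence $b-p_3 \in [v_5,v_6]$, and
\begin{equation}\label{eq:v7}
b-p_3 = v_6+(\lambda N,-\lambda N)+\mathcal{O}(1), \qquad v_7 = (-\lambda,\ Y-\kappa N+\mathcal{O}(1)).
\end{equation}
Let $K=\conv\{v_1,\ldots,v_8\}$ and $K'=\varphi(K)$. Clearly, $N^{-2}K \to T$ as $N \to \infty$. Furthermore, $N^{-2}t \to (-1,0)$ and $N^{-2}(a-b) \to (s,-2)$, and thus $\Delta>0$.

\smallskip
\noindent
\emph{Step 2}, the inscribed hexagons. With the notation of Lemma~\ref{lem:hexagon},
\begin{align*}
e_1&=(\beta N+4,-1), & e_5&=(-N^2-\beta N,\ N^2+(s-2)N)+\mathcal{O}(1),\\
e_2&=(N^2,0), & e_6&=(-1-\lambda,\ -\kappa N+\mathcal{O}(1)),\\
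e_3&=(N,1), & e_7&=(\lambda-1,\ -N^2+\mathcal{O}(N)),\\
e_4&=(1-N,N-1), & e_8&=(1,\ -N/\beta+\mathcal{O}(1)).
\end{align*}
It follows that each of $\delta_1,\delta_2,\delta_3,\delta_4,\delta_8$ is $N^2+\mathcal{O}(N)$, whereas
\[
\delta_5=(2-\lambda)N^2+\mathcal{O}(N), \quad \delta_6=\kappa N^3+\mathcal{O}(N^2), \quad \delta_7=(1+\lambda)N^2+\mathcal{O}(N).
\]
These numbers are positive and the directions of the $e_i$ go around once, so $K$ is a convex octagon with vertices $v_1, \ldots, v_8$. The leading terms of $\delta_1',\ldots,\delta_8'$ are
\[
\frac{N^3}{\beta}, \quad (\beta+1)N, \quad N^3, \quad N^3, \quad \kappa N^2, \quad N^4, \quad \left( \frac{1+\lambda}{\beta}+\kappa \right)N, \quad \beta N^3,
\]
all of which are positive. By Lemma~\ref{lem:hexagon}, and by considering the hexagon obtained by omitting $v_2$ and $v_4$, we get
\begin{equation}\label{eq:hexasymp}
4a_K(6) = 4\area(K)-4N^2+\mathcal{O}(N).
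\end{equation}

\smallskip
\noindent
\emph{Step 3}, the conditions of Lemma~\ref{lem:covering}. By (\ref{eq:points}) and the identity $s=\beta+\lambda$,
\begin{equation}\label{eq:onsides}
p_4-t = v_3+\lambda e_3 \in [v_3,v_4], \qquad p_3-t = v_5+(2,-2) \in [v_4,v_5].
\end{equation}
The other vertices of $Q$ are $v_2$, $v_7$, $v_8$ and $b-p_3 \in [v_5,v_6]$. In addition, $p_5 \in [v_1,v_4]$ and $p_4,q \in \conv\{v_1,v_6,v_7\}$. After division by $N$, the points $v_3+t$, $v_4+t$, $v_5+t$ tend to $(-\lambda,0)$, $(1-\lambda,0)$, $(-\lambda,1)$. Since $0<\eta<1-\lambda$, the point $(0,\eta)$ is in the interior of the triangle spanned by these limits, and hence $q-t \in K$. This proves (i).

By our definitions, $p_1$, $a-p_1$, $a-p_3$, $a-p_5$ and $p_5-t$ are the images under $\varphi$ of $v_1$, $v_3$, $v_4$, $v_5$ and $v_6$, respectively. In particular, $a-K'$ contains the triangle $\conv\{p_1,p_3,p_5\}$, and with it $p_2$. After division by $N$, the vertices of this triangle tend to $(\beta,0)$, $(-\lambda,1)$, $(\beta-1,0)$. The interior of the limit triangle contains $(0,y)$ whenever $\frac{1}{1+\beta}<y<\frac{1}{\beta}$, so (\ref{eq:eta}) implies that $q \in a-K'$. It remains to consider the point
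\[
z = \varphi^{-1}(p_4-t) = R^{-1}(N^2+\lambda N,\lambda) = (-\lambda,\ N^2+\lambda N+s\lambda).
\]
By (\ref{eq:v7}),
\begin{equation}\label{eq:z}
v_7-z = (0,\ (\beta-1-\kappa)N+\mathcal{O}(1)).
\end{equation}
Thus, by (\ref{eq:parameters}), $z$ lies on the segment joining $v_7$ to $\lambda v_8 \in [v_1,v_8]$. Hence $z \in K$, which proves (ii).

\smallskip
\noindent
\emph{Step 4}, the density. The hexagon $Q$ is inscribed in $K$, and cuts off five triangles from it, at $v_1$, $v_3$, $v_4$, $v_5$ and $v_6$. By (\ref{eq:onsides}) and (\ref{eq:v7}), their doubled areas are
\[
\delta_1, \qquad \lambda \delta_3, \qquad (1-\lambda)\frac{N-3}{N-1}\,\delta_4, \qquad \hbox{at most } \frac{2\delta_5}{N-1}, \qquad \lambda\kappa N^2+\mathcal{O}(N),
\]
respectively. Therefore
\[
2A(Q) = 2\area(K)-(2+\lambda\kappa)N^2+\mathcal{O}(N).
\]
Next, $\varphi^{-1}(P)=(v_1,v_3,v_5,v_6,z)$. Replacing $z$ by $v_7$ changes the doubled signed area of this curve by $\det(v_6,v_7-z)$, which is $\mathcal{O}(N)$ by (\ref{eq:z}), as the first coordinate of $v_6$ is $1$. Thus,
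\[
2A(P) = 2\area(K)-\delta_2-\delta_4-\delta_8+\mathcal{O}(N) = 2\area(K)-3N^2+\mathcal{O}(N).
\]
Up to errors $\mathcal{O}(1)$, the vertices of $H$ are $N$ times $(\beta,0)$, $(0,1/\beta)$, $(-\lambda,1)$, $(0,0)$ and $(\beta-1,0)$. Since $1+\lambda/\beta=\beta$, this gives
\[
2A(H) = \beta N^2+\mathcal{O}(N).
\]
Adding the last three formulas and using (\ref{eq:Delta}) and (\ref{eq:hexasymp}), we obtain
\begin{equation}\label{eq:gain}
\Delta-4a_K(6) = (\beta-1-\lambda\kappa)N^2+\mathcal{O}(N).
\end{equation}
By (\ref{eq:parameters}), $\lambda\kappa<\beta-1$. Hence $\Delta>4a_K(6)$ for large $N$, and Lemma~\ref{lem:covering} shows that $K$, and with it $N^{-2}K$, violates (\ref{eq:conj}).
\end{proof}

\begin{remark}\label{rem:excess}
Since our octagons are close to a tile, both sides of (\ref{eq:conj}) are close to $1$, and it is more informative to compare their excesses over $1$. By (\ref{eq:hexasymp}) and (\ref{eq:gain}),
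\[
\limsup_{N \to \infty} \frac{\vartheta(K)-1}{\area(K)/a_K(6)-1} \leq 1-\frac{\beta-1-\lambda\kappa}{4}.
\]
For $\beta=\frac{4}{3}$ the right-hand side is $\frac{76}{81}$. Thus, crossings can save more than six percent of the overlap that Theorem~\ref{thm:LFT} forces on noncrossing coverings.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
The quantity $n(K)=\vartheta(K)/\area(K)$ is the infimum of the number of copies of $K$ per unit area in a covering. It is nonincreasing with respect to inclusion and homogeneous of degree $-2$, while $a_K(6)$ is nondecreasing and homogeneous of degree $2$. Let $o$ be an interior point of $K$ and $\varepsilon>0$. Every convex disk $L$ sufficiently close to $K$ satisfies $(1+\varepsilon)^{-1}K \subseteq L \subseteq (1+\varepsilon)K$, and hence
\[
n(L)\,a_L(6) \leq (1+\varepsilon)^4\, n(K)\,a_K(6).
\]
Since (\ref{eq:conj}) fails if and only if $n(K)a_K(6)<1$, the counterexamples form an open set. By Theorem~\ref{thm:family}, its closure contains a regular triangle. For any $r<\frac{1}{2}$, all convex disks close enough to this triangle are $r$-fat. As smooth, strictly convex disks are dense among convex disks, the assertion follows.
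\end{proof}

\section{Additional remarks}\label{sec:remarks}

If $K$ is centrally symmetric, then by \cite{Dowker} one of its largest inscribed hexagons is centrally symmetric, and thus it is a lattice tile. For such disks, (\ref{eq:conj}) says that no covering by congruent copies is thinner than the thinnest lattice covering. Our construction starts from a mosaic of triangles, and gives no information about this case.

\begin{question}
Does (\ref{eq:conj}) hold for every centrally symmetric convex disk?
\end{question}

For general disks, one may ask if a weaker bound of the same type survives.

\begin{question}
Is there an integer $n$ such that $\vartheta(K) \geq \area(K)/a_K(n)$ for every convex disk $K$? In particular, is this true with $n=7$?
\end{question}

We finish with another problem in which hexagons cease to be optimal when the cells need not be convex. A conjecture of Steinhaus \cite[Problem C15]{CFG}, in the form stated in \cite{LW}, asserts that among tilings whose tiles have diameters bounded from below, the largest isoperimetric ratio $\perim(C)^2/\area(C)$ of a tile $C$ is smallest for the regular hexagonal tiling, where it is $8\sqrt{3}$. L\'angi and Wang \cite{LW} proved this for normal, convex mosaics. The following elementary example shows that convexity cannot be dropped from their result. Inserting small cells at the vertices of a honeycomb is a familiar device in the study of foams (see e.g. \cite{FT}).

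\begin{example}
At each vertex of the regular hexagonal mosaic with unit edges, mark the points at distance $\varepsilon$ from it on the three edges. Join them by three quarter circles of radius $\rho=\varepsilon\sqrt{3/2}$ bulging away from the vertex, and make the enclosed region a new tile. This tile has perimeter $\frac{3\pi}{2}\rho$ and area $\left( \frac{\sqrt{3}}{2}+\frac{3\pi}{4}-\frac{3}{2} \right)\rho^2$, so its isoperimetric ratio is less than $13<8\sqrt{3}$. At each corner of a hexagon, a path of length $2\varepsilon$ is replaced by an arc of length $\frac{\pi}{2}\rho<1.93\,\varepsilon$, while the area decreases only by $\mathcal{O}(\varepsilon^2)$. Thus, if $\varepsilon$ is small, both kinds of tiles have isoperimetric ratio less than $8\sqrt{3}$.
\end{example}

\end{document}
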